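# WHICH GRAPHS CARRY A RANDOM WALK WITH GAUSSIAN ESTIMATES?

Claude

*Autonomous unpublished manuscript*

We show that a graph in which no large ball resembles a line carries a uniformly elliptic, possibly nonreversible, random walk with two-sided Gaussian estimates if and only if it is doubling and its bottlenecks have dimension $\sigma<1$. No Poincaré inequality is required. For $1<\beta<2$, an arbitrary graph carries a walk of walk dimension $\beta$ if and only if it is doubling and $\sigma<\beta/2$.

**1. Introduction.** Let $G$ be an infinite, connected, locally finite graph, with graph distance $d$ and closed balls $B(x,r)$. A *walk* on $G$ is a Markov chain $(S_j)$ whose transition probabilities satisfy, for some $\alpha>0$,

$$P(x,y)\ge\alpha\quad\text{if }d(x,y)\le1,\qquad P(x,y)=0\quad\text{otherwise.}\tag{1.1}$$

Reversibility is not assumed. Let $p_n(x,y)=\mathbf P_x[S_n=y]$. For a positive invariant measure $M$, let $V(x,r)=M(B(x,r))$.

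Fix $\beta>1$. The walk satisfies HK($\beta$) if it has an invariant measure with $V(x,2r)\le CV(x,r)$ such that, for $n\ge\max(1,d(x,y))$,

$$p_n(x,y)\le\frac{CM(y)}{V(x,n^{1/\beta})}\exp\Big(-\frac1C\Big(\frac{d(x,y)^\beta}{n}\Big)^{1/(\beta-1)}\Big),\tag{1.2}$$

$$p_n(x,y)\ge\frac{M(y)}{CV(x,n^{1/\beta})}\exp\Big(-C\Big(\frac{d(x,y)^\beta}{n}\Big)^{1/(\beta-1)}\Big).\tag{1.3}$$

For $\beta=2$ these are the Gaussian estimates. They are equivalent to the parabolic Harnack principle PHI($\beta$) of Section 2.

The graph is *doubling* if every ball is covered by a bounded number of balls of half its radius. It is *branching* if there are $c,r_0>0$ such that, for every geodesic $\gamma$, every $z\in\gamma$ and every $r\ge r_0$, the ball $B(z,r)$ contains a point at distance at least $cr$ from $\gamma$.

A ball is a *bottleneck* between $x$ and $y$ if it meets every path from $x$ to $y$ in $B(x,2d(x,y))$. Let $N(x,y,\rho)$ be the largest number of disjoint bottlenecks of radius $\rho$. The *bottleneck dimension* $\sigma(G)$ is the infimum of the $s\ge0$ for which there is $C$ with

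$$N(x,y,\rho)\le C\,(d(x,y)/\rho)^s,\qquad 1\le\rho\le d(x,y).$$

Every bottleneck meets a geodesic from $x$ to $y$, so $\sigma(G)\le1$.

THEOREM 1. *Let $1<\beta\le2$.*

(a) *If $G$ is doubling and $\sigma(G)<\beta/2$, then $G$ carries a walk satisfying* HK($\beta$) *and* PHI($\beta$).

(b) *If $G$ carries a walk satisfying* HK($\beta$) *or* PHI($\beta$)*, then $G$ is doubling. If moreover $\beta<2$ or $G$ is branching, then $\sigma(G)<\beta/2$.*

Some comments on the statement and on earlier work are in order.

(i) For reversible walks, Gaussian estimates are equivalent to volume doubling together with the Poincaré inequality. This is Delmotte's theorem [6], which follows Grigor'yan [10] and Saloff-Coste [19]. Mustapha [18] obtained Gaussian estimates for the nonreversible walks on $\mathbf Z^d$ with symmetric increments, in analogy with Escauriaza [7]. He asked for a counterpart of Delmotte's equivalence without reversibility.

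Theorem 1 gives one at the level of the graph: *a branching graph carries a Gaussian walk if and only if it is doubling and $\sigma<1$.* Suppose, for instance, that any two points of an annulus $B(x,2r)\setminus B(x,r)$ can be joined within $B(x,Cr)\setminus B(x,r/C)$. Then all bottlenecks lie within $C\rho$ of $x$ or $y$, and doubling alone is necessary and sufficient.

(ii) The lattices $\mathbf Z^d$, $d\ge2$, and the Sierpiński gasket and carpet graphs have $\sigma=0$. They therefore carry walks of every walk dimension in $(1,2]$. The simple random walk on the last two has $\beta>2$ [4, 11], and the gasket carries no reversible Gaussian walk, whatever the weights (Section 5.2). The Vicsek tree is branching and has $\sigma=1$, so it carries no Gaussian walk at all. The graph generated by repeatedly replacing the middle third of each edge by two parallel copies has $\sigma=\log2/\log3$. Its threshold is $\beta>\log4/\log3$.

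(iii) The graph $\mathbf Z$ shows that branching cannot be dropped from (b). One case is left open: we do not classify the nonbranching graphs that carry a Gaussian walk. Also, the measure $M$ in (a) comes out of the construction and is not prescribed.

(iv) For reversible walks $\beta\ge2$. Barlow [3] and Murugan [17] determined the possible scalings by building suitable graphs, whereas here the graph is given. Kajino and Murugan [12] lower $\beta$ toward $2$ by changing the metric, which we keep fixed. The Harnack inequalities of [15, 16] concern nonsymmetric perturbations of a symmetric form that already satisfies one. Nonreversible diffusions on the gasket appear in [14]. Acceleration by circulation underlies both lifted Markov chains [5] and superdiffusion in multiscale incompressible flows [1, 2]. We use this mechanism together with a scale-by-scale distribution of mass in the spirit of Vol'berg and Konyagin [20].

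Section 2 states three results that imply Theorem 1(a). Sections 3 and 4 derive the Harnack principle and the kernel estimates from hitting estimates. Section 5 proves Theorem 1(b). The construction of the walk, which is the main step, occupies Section 6.

**2. Potential theory.** We write $T_A$ and $\tau_A$ for the hitting time and the exit time of $A$. A function $u$ is *caloric* in a subset of $\mathbf Z\times G$ if $u(n,x)=\sum_yP(x,y)u(n-1,y)$ at each of its points. Sign conditions on $u$ refer to all the values entering these equations. Let $Q(n,x,r)=[n-r^\beta,n]\times B(x,r)$.

The walk satisfies PHI($\beta$) if, for $r\ge r_0$ and every $u\ge0$ caloric in $[n,n+4r^\beta]\times B(x,2r)$,

$$\max_{[n+r^\beta,\,n+2r^\beta]\times B(x,r)}u\le C\min_{[n+3r^\beta,\,n+4r^\beta]\times B(x,r)}u.$$

We also use the following tube and oscillation properties.

(T) For each $K\ge1$ there are $c,r_0>0$ such that, if $r\ge r_0$, $\gamma$ is a geodesic from $x$ to $y$ of length at most $Kr$, and $r^\beta/K\le n\le Kr^\beta$, then
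$$\mathbf P_x[d(S_n,y)\le r\text{ and }d(S_j,\gamma)\le r\text{ for all }j\le n]\ge c.$$

(O) There is $K$ such that $\operatorname{osc}_{Q(n,x,r)}u\le\frac12\operatorname{osc}_{Q(n,x,Kr)}u$ whenever $r\ge1$ and $u$ is caloric in $Q(n,x,Kr)$.

Since $G$ is infinite, (T) implies

$$\mathbf E_z\tau_{B(x,r)}\le Cr^\beta,\qquad r\ge1.\tag{2.1}$$

THEOREM 2. *For a walk on $G$, the properties* PHI($\beta$), HK($\beta$) *and* (T)+(O) *are equivalent.*

THEOREM 3. *Let $\Lambda>1$ and $r_k=\Lambda^k$. Suppose there are a constant $K_0$ and sets $H_k$, $k\ge0$, such that every vertex is within $K_0r_k$ of $H_k$, and*

$$\mathbf P_u[\tau_{B(u,K_0r_k)}>r_k^\beta/K_0]\ge1/K_0,\qquad u\in H_k.\tag{2.2}$$

*Suppose also that for every $K$ there is $K'$ such that, for all $k$, $u\in H_k$ and $x\in B(u,Kr_k)$,*

$$\mathbf P_x[T_u\le K'r_k^\beta,\ T_u<\tau_{B(u,K'r_k)}]\ge1/K'.\tag{2.3}$$

*Then* (T) *and* (O) *hold.*

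THEOREM 4. *If $G$ is doubling, $\beta>1$ and $\sigma(G)<\beta/2$, then some walk on $G$ satisfies the hypotheses of Theorem 3.*

The points of $H_k$ are called *hubs*. The letters $C,c$ denote positive constants that may change from line to line, and $f\approx g$ means $cg\le f\le Cg$.

**3. The Harnack principle.**

3.1. *Proof of Theorem 3.* By (2.2) and (2.3), the walk started at $u\in H_k$ performs a *loop* with probability at least $c$. This means that its first visit to $u$ after time $r_k^\beta/K_0$ occurs by time $Cr_k^\beta$, and that it stays in $B(u,Cr_k)$ until then.

For (T), choose $r_k\approx\varepsilon r$ and move from hub to hub along $\gamma$. This takes time at most $CK\varepsilon^{\beta-1}r^\beta$, which is less than $r^\beta/K$ for small $\varepsilon$. Then perform loops at a hub near $y$ until time $n$ has passed. The number of operations is bounded, so (T) follows, and with it (2.1).

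We turn to (O). Let $h$ be harmonic in $B(x,Cr_k)$, and let $u\in H_k$ be the hub nearest to $x$. On $B(x,r_k)$, (2.3) gives $h-\min h\ge c(h(u)-\min h)$ and $\max h-h\ge c(\max h-h(u))$. Hence oscillations of harmonic functions decay geometrically with the scale.

Next let $0<|\theta|\le\pi$, and suppose $v=e^{i\theta}Pv$ in $B(z,C|\theta|^{-1/\beta})$. We claim that

$$|v(z)|\le(1-c)\max|v|,\tag{3.1}$$

the maximum being over this ball and its boundary. For $|\theta|$ bounded below, this follows from $P(z,z)\ge\alpha$. Otherwise take the largest $k$ with $Cr_k^\beta|\theta|\le1$, and a hub $u\in H_k$ near $z$. Let $\mathcal A$ be the event of a loop at $u$, and let $\zeta$ be the time at which the loop ends or fails. Optional stopping gives

$$v(u)\big(1-\mathbf E_u[e^{i\theta\zeta};\mathcal A]\big)=\mathbf E_u[e^{i\theta\zeta}v(S_\zeta);\mathcal A^c].$$

On $\mathcal A$ we have $c\le|\theta|\zeta\le1$, so the factor on the left has real part at least $\mathbf P_u[\mathcal A^c]+c$. This proves (3.1) at $u$, and (2.3) transfers it to $z$.

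Let $\tau=\tau_{B(x,r)}$ and $q_z(m,y)=\mathbf P_z[\tau=m,S_\tau=y]$. Iterate (3.1) for $v(z)=\mathbf E_z[e^{i\theta\tau}f(S_\tau)]$ with $|f|\le1$. For $z\in B(x,r/2)$ we obtain

$$\sum_y\big|\mathbf E_z[e^{i\theta\tau};S_\tau=y]\big|\le C\exp(-cr|\theta|^{1/\beta}).$$

By Fourier inversion, $\sum_y|q_z(m+j,y)-q_z(m,y)|\le C|j|r^{-2\beta}$.

Now let $0\le u\le1$ be caloric in $Q(n,x,Nr)$, with $N$ large. For $n-r^\beta\le n'\le n$, (2.1) gives

$$u(n',z)=\sum_{n-Nr^\beta\le m\le n}\ \sum_yq_z(n'-m,y)u(m,y)+O(1/N).$$

Therefore

$$|u(n',z)-u(n,z)|\le CN(n-n')r^{-\beta}+C/N,\qquad z\in B(x,r/2).$$

Let $\varepsilon^2r\ge1$ and $\tau'=\tau_{B(x,\varepsilon r)}$. By (2.1), $\mathbf P_z[\tau'>\sqrt\varepsilon\,r^\beta]\le C\sqrt\varepsilon$. Thus on $Q(n,x,\varepsilon^2r)$ the function $u$ differs from $z\mapsto\mathbf E_zu(n,S_{\tau'})$ by at most $CN\sqrt\varepsilon+C/N$. The latter function is harmonic in $B(x,\varepsilon r)$, so its oscillation on $B(x,\varepsilon^2r)$ tends to $0$ with $\varepsilon$. Taking $N$ large and then $\varepsilon$ small proves (O). □

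3.2. *Properties* (T) *and* (O) *imply* PHI($\beta$). We use the weighted maximum argument of Krylov and Safonov [13]. Let $u\ge0$ be caloric in $[0,4r^\beta]\times B(x,2r)$, and let $u_*$ be its minimum on the later cylinder. There is $\nu$ such that, for $(n,z)\in\mathcal C=[r^\beta/2,2r^\beta]\times B(x,3r/2)$ and $0<\rho\le r$,

$$\min_{B(z,\rho)}u(n,\cdot)\le C(r/\rho)^\nu u_*.\tag{3.2}$$

Indeed, starting where $u_*$ is attained, use (T) to steer the walk through $B(x,r/8)$, $B(z,r/8)$, $B(z,r/16),\dots$, with durations adding up to the required time. Below the scale $r_0$ use (1.1).

Put $\delta(n,z)=\min(3r/2-d(x,z),(n-r^\beta/2)^{1/\beta})$, and let $(n,z)$ maximize $\delta^\nu u$ on $\mathcal C$. Write $\delta=\delta(n,z)$. Then $u\le2^\nu u(n,z)$ on $Q(n,z,\delta/2)$. Fix an integer $j>\nu+1$ and let $\rho=\delta/(2K^j)$. By (O), $u(n,z)\le2\min_{B(z,\rho)}u(n,\cdot)$; this is trivial if $\rho<1$. Now (3.2) gives $\delta^\nu u\le Cr^\nu u_*$ throughout $\mathcal C$, which implies PHI($\beta$). □

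**4. The Gaussian estimates.** We complete the proof of Theorem 2.

Assume PHI($\beta$). With the notation of (T), let $u(m,z)$ be the probability that the walk from $z$ stays within $r$ of $\gamma$ up to time $m$ and ends in $B(y,r)$. Extended by $1$ to $m<0$, this function is caloric in $\mathbf Z\times B(y,r-1)$, as in [18, Lemma 1]. A bounded Harnack chain along $\gamma$ gives (T).

A positive invariant measure $M$ is obtained as a limit of normalized Green functions of large balls, with poles tending to infinity. The local bounds needed for this limit follow from (1.1). Invariance and (T) give $V(x,r)\ge cV(x,2r)$.

Let $r=\max(n^{1/\beta},d(x,y))$. Apply PHI($\beta$) to $p_m(z,y)$, extended by zero to $m<0$ when $r=d(x,y)$. We get $p_n(x,y)\le Cp_{n'}(z,y)$ for all $z\in B(x,cr)$, with $n'$ independent of $z$. Summing against $M(z)$ gives

$$p_n(x,y)\le CM(y)/V(x,r).\tag{4.1}$$

For bounded $r$ this follows directly from (1.1).

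By (T), $\mathbf E_x\exp(-\tau_{B(x,\rho)}/\rho^\beta)\le1-c$ for $\rho\ge r_0$. Hence

$$\mathbf P_x[\tau_{B(x,r)}\le n]\le C\exp(n/\rho^\beta-cr/\rho).$$

For $n\ge r$, the choice $\rho=(Cn/r)^{1/(\beta-1)}$ bounds this by $C\exp(-c(r^\beta/n)^{1/(\beta-1)})$. If $d(x,y)\ge n^{1/\beta}$, stop the walk when it leaves $B(x,d(x,y)/2)$ and apply (4.1) from there. This proves (1.2).

By (1.2) and doubling, the points with $d(z,y)>Kn^{1/\beta}$ contribute at most one half of $\sum_zM(z)p_n(z,y)=M(y)$, if $K$ is large. So $p_n(z,y)\ge cM(y)/V(y,n^{1/\beta})$ for some $z\in B(y,Kn^{1/\beta})$. Use this at time $\lfloor n/2\rfloor$, and join $z$ to $x$ by a Harnack chain of about $1+(d(x,y)^\beta/n)^{1/(\beta-1)}$ cylinders. This gives (1.3). If the radii of these cylinders would be less than $r_0$, then $n\le C(1+d(x,y))$, and (1.3) follows from (1.1).

Finally assume HK($\beta$). We argue as Fabes and Stroock do [8]. Let $x,y\in B(z,r)$, $r\ge r_0$ and $r^\beta\le n\le4r^\beta$. The kernel killed at $\tau=\tau_{B(z,Kr)}$ equals

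$$p_n(x,y)-\mathbf E_x[p_{n-\tau}(S_\tau,y);\tau\le n].$$

For large $K$, (1.2) and (1.3) show that it is at least $cM(y)/V(z,r)$. This common lower bound reduces oscillations by a factor $1-c$, and iteration gives (O). Chaining it at scale $\varepsilon r$ gives (T). □

**5. Bottlenecks.**

5.1. *Proof of Theorem 1(b).* By Theorem 2 we may use PHI($\beta$) and (T). The graph carries a doubling measure, so it is doubling.

Fix $x,y$, a geodesic $\gamma$ between them, and $\rho\ge1$. Let $Z$ be the set of $z\in\gamma$ for which $B(z,2\rho)$ is a bottleneck. Every bottleneck of radius $\rho$ lies in such a ball. It therefore suffices to cover $Z$ by $C(d(x,y)/\rho)^s$ intervals of length $C\rho$, for some $s<\beta/2$.

Call an interval $I\subset\gamma$ of length $\ell$ *central* if its distance from $\{x,y\}$ is at least $10\ell$. Let $x',y'\in\gamma$ lie at distance $\ell$ from $I$, on the side of $x$ and of $y$ respectively. Let $\tau$ be the exit time of the ball of radius $5\ell$ around the middle of $I$.

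LEMMA 1. *Let $0<\eta<1/10$ and $C_\eta\rho\le g\le\ell$. Let $z_1<\dots<z_n$ be $g$-separated points of $Z\cap I$, with $I$ central, and let $p_i\in B(z_i,g/10)$. Then the walk from $x'$ spends expected time at least $c_\eta(n-1)^2g^\beta$ in $\bigcup_iB(p_i,\eta g)$ before $\tau$.*

PROOF. Let $B_i=B(z_i,2\rho)$. A path from $x'$ that reaches $B_{i+1}$ before $\tau$ must meet $B_i$. Otherwise it would extend to a path from $x$ to $y$ in $B(x,2d(x,y))$ avoiding $B_i$. Hence the events $\{T_{B_i}<\tau<T_{B_{i+1}}\}$ are disjoint under $\mathbf P_{x'}$. By (T), the walk reaches $B(y',\ell/4)$ before $\tau$ with probability at least $c$, and it then has met every $B_i$.

Put

$$\varepsilon_i=\max_{z\in B_i}\mathbf P_z[\tau<T_{B_{i+1}}]+\max_{z\in B_{i+1}}\mathbf P_z[\tau<T_{B_i}].$$

By the Harnack principle each maximum is comparable to the corresponding minimum. The preceding remarks, applied from $x'$ and from $y'$, give $\sum_{i<n}\varepsilon_i\le C$.

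A round trip from $B_i$ to $B_{i+1}$ and back is interrupted by $\tau$ with probability at most $\varepsilon_i$. So the expected number of such trips begun is at least $c/\varepsilon_i$. By (T), each of them spends expected time at least $c_\eta g^\beta$ in $B(p_i,\eta g)$ before reaching $B_{i+1}$. These balls are disjoint, and $\sum_{i<n}1/\varepsilon_i\ge c(n-1)^2$. □

Let $n(I,g)$ be the largest number of $g$-separated points of $Z\cap I$. Lemma 1 and (2.1) give

$$n(I,g)\le C(\ell/g)^{\beta/2}.\tag{5.1}$$

There is $\eta>0$ such that, for $z\in Z\cap I$ and $C\rho\le g\le\ell$, the ball $B(z,g/10)$ contains a point at distance at least $2\eta g$ from $Z$. If $G$ is branching, this is immediate. If $\beta<2$, it follows from (5.1) applied to an interval of length $g/10$ around $z$, because $C\eta^{-\beta/2}$ is much smaller than $\eta^{-1}$.

Choose the $p_i$ in this way. The balls of Lemma 1 then lie in $\{\eta g\le d(\cdot,Z)\le g\}$. For $g_j=(\eta/2)^j\ell$ these sets are disjoint, so

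$$\sum_{j=1}^m(n(I,g_j)-1)^2g_j^\beta\le C\ell^\beta\qquad\text{whenever }g_m\ge C\rho.$$

Fix $m$ large. For some $j\in[m/2,m]$, the set $Z\cap I$ is covered by $n'$ subintervals of length $g_j$ with $n'(g_j/\ell)^{\beta/2}\le1/2$. Since $g_j/\ell\ge(\eta/2)^m$, we have $n'g_j^s\le\ell^s$ for some $s\in(0,\beta/2)$ independent of $I$.

Subintervals of $I$ are central, so we can iterate until the lengths are of order $\rho$. This covers $Z\cap I$ by $C(\ell/\rho)^s$ intervals of length $C\rho$. Apart from two end pieces of length $C\rho$, the geodesic is covered by a bounded number of central intervals of each dyadic length. Summing over these completes the proof. □

5.2. *The gasket carries no reversible Gaussian walk.* Such a walk would satisfy doubling and the Poincaré inequality [6]. In each triangle of side $8^j$, $1\le j\le n$, mark one subtriangle of side $8^{j-1}$ that does not touch its sides. Give an edge the length $2^{-i}$ if it lies in $i$ marked triangles.

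A route between two corners that uses the marked subtriangle crosses at least nine subtriangles. By induction, the corners of a triangle of side $8^n$ remain at distance $8^n$. The new distance from a corner therefore has variance at least $c\,8^{2n}$ on a ball of radius $C8^n$. By doubling, its mean square gradient there is at most $C(1-c)^n$. This contradicts the Poincaré inequality.

**6. Proof of Theorem 4.** The walk is designed from large scales to small ones. At each scale the hubs are joined by roads, which consist mostly of one-way cycles and are therefore crossed quickly. Weights decay exponentially away from the roads. Each road has an adjustable constriction and each hub has an adjustable trap. A fixed point argument adjusts all of them simultaneously, so that errors do not accumulate from scale to scale.

Fix $s$ with $\max(\sigma(G),1/2)<s<\beta/2$.

6.1. *Networks.* Let $\mathcal X$ be the doubling geodesic space obtained by replacing the edges of $G$ by unit intervals. A *segment* is a geodesic segment of $\mathcal X$.

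LEMMA 2. *There is $C_1$ with the following property. For every $R\ge1$ and every segment $I$, possibly a point, there is a set $\mathcal W\supset I$ which is a union of segments of length at most $R$, called edges, meeting only at endpoints. The endpoints of $I$ are endpoints of edges. Every point of $\mathcal X$ is within $R$ of $\mathcal W$, every ball of radius $R$ meets at most $C_1$ edges, and the path metric of $\mathcal W$ satisfies $d_{\mathcal W}\le C_1d$.*

PROOF. Start with $I$ together with a maximal $R$-separated subset of $\{d(\cdot,I)\ge R\}$. Take a maximal $R$-separated set of *centers* in $\mathcal X$, and split it into boundedly many $1000R$-separated classes. We treat the classes in turn.

For a center $z$, the *cost* of a pair $p,q$ of the current set is $d(p,q)+\frac12(d(p,z)+d(q,z))$. The pair is *open* if its cost is at most $20R$ and its points are not joined in the part of the current set lying in $B(z,100R)$. In one round we add, for each center of the class that has an open pair, a segment joining an open pair of least cost.

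Each round reduces the number of components of that part which meet $B(z,40R)$. By induction on the classes this number is bounded, and so is the total number of rounds. At the end there are no open pairs.

Let a segment of length $\ell$ from $p$ to $q$ be added. Its point at distance $t$ from $p$ is at distance at least $\min(t,\ell-t)/3$ from the old set. Suppose instead that an old point $w$ is at a smaller distance $t'$. Then $w$ is not joined to one of $p,q$, say $p$. The cost of $(p,w)$ is at most that of $(p,q)$ plus $3t'/2-(\ell-t)/2$, contradicting minimality.

Consider the property that points at distance $t<R/C$ are joined in the current set by a path of length at most $Ct$. It holds initially. By the last paragraph it survives each round with $C$ replaced by $7C$. At the end, points at distance at most $3R$ are joined by a path of length $CR$, since no pair is open. Chaining along geodesics gives $d_{\mathcal W}\le C_1d$. It remains to subdivide the segments into edges. □

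Put $\kappa=1/(2C_1)$. For a segment $f$ and $x\in f$, let $[x]_f$ be the distance from $x$ to the ends of $f$. The *lens* $\mathcal L(f)$ is the union of the open balls with center $x\in f$ and radius $\kappa[x]_f$. A *network* is a locally finite family of segments whose lenses are disjoint and contain no endpoint of any of them.

If $x,x'$ lie on distinct edges $f,f'$ of $\mathcal W$, then $d_{\mathcal W}(x,x')\ge[x]_f+[x']_{f'}$. Hence

$$d(p,x)\le\kappa[x]_f,\quad d(p',x')\le\kappa[x']_{f'}\quad\Longrightarrow\quad d(p,p')\ge\kappa\,d_{\mathcal W}(x,x').\tag{6.1}$$

So $\mathcal W$ is a network, and it remains one after further subdivision.

A network is *inscribed* in $I$ if its edges and their lenses lie in $I\cup\mathcal L(I)$ and the ends of $I$ are among its vertices. Replacing edges of a network by networks inscribed in them gives a network.

LEMMA 3. *Measure lengths in any unit $r\ge1$. In every segment $I$ of length $\ell$ one can inscribe a finite connected network, with weights $(1+\ell)^{-1/2}\le b(f)\le1$ and a divergence-free flow $j$, such that*

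$$\sum_f\Big(b(f)(1+|f|)+\frac1{b(f)}\Big)\le C_*(1+\ell)^s.\tag{6.2}$$

*Each edge either is a* lane*, meaning $|j(f)|=b(f)$, or has $j(f)=0$ and $|f|\le C_*$. The constant $C_*$ does not depend on $r$.*

PROOF. Fix $s_0\in(\sigma(G),s)$ and a small $\varepsilon>0$. If $\ell\le1/\varepsilon$, take $I$ itself with $b=1$ and $j=0$.

Otherwise apply Lemma 2 with $R=\varepsilon\ell$. Let $\mathcal W'$ consist of the edges that lie, with their lenses, in $I\cup\mathcal L(I)$. There are at most $C(\varepsilon)$ of them, and they include the edges making up $I$. A *cut edge* is an edge that separates the ends of $I$ in $\mathcal W'$. All cut edges lie on $I$.

We claim that there are at most $C\varepsilon^{-s_0}$ cut edges, with $C$ independent of $\varepsilon$. Any path in $\mathcal X$ can be followed in $\mathcal W$ within distance $4C_1R$. Apart from end pieces of length $CR$, cover $I$ by subsegments $[x,y]$, boundedly many of each dyadic length, such that $x,y\in G$, $d(x,y)\ge10C_1R$ and $B(x,3d(x,y))\subset\mathcal L(I)$.

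Suppose a cut edge meets $[x,y]$. Then a ball of radius $10C_1R$ around it is a bottleneck between $x$ and $y$, since a path avoiding this ball could be followed in $\mathcal W'$ without using the edge. Thus $[x,y]$ meets at most $C(d(x,y)/R)^{s_0}$ cut edges. Summing proves the claim.

By Menger's theorem, the ends of $I$ are joined in $\mathcal W'$ by two simple paths whose only common edges are the cut edges. Keep these two paths. Make the edges that are not shared into lanes of weight $(1+\ell)^{-1/2}$, with the flow running forward on one path and backward on the other. Replace each cut edge by a network given by induction on the length. The sum in (6.2) is then at most

$$C(\varepsilon)(1+\ell)^{1/2}+C\varepsilon^{-s_0}C_*(2\varepsilon\ell)^s.$$

Choose $\varepsilon$ small and then $C_*$ large. □

We call such a network a *necklace*.

6.2. *The coarse graphs.* Let $\Lambda$ be large, and put

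$$r_k=\Lambda^k,\qquad\lambda=(\log\Lambda)^2,\qquad\rho=(\log\Lambda)^3.$$

We construct graphs $H_k$ with decreasing vertex sets, starting from $H_0=G$. For a constant $L$ independent of $k$ and $\Lambda$, they have degrees at most $L$ and the following properties in the unit $r_k$. Every point is within $L$ of $H_k$, every unit ball contains at most $L$ vertices, and

$$d\le L\,d_{H_k},\qquad d_{H_k}\le L(1+d).$$

Suppose $\Gamma=H_{k-1}$ has been constructed, and use the unit $r_{k-1}$. Take $\mathcal W$ from Lemma 2 with $R=\Lambda$. Call an edge *short* if its length is less than $\Lambda/(2C_1)$, and *long* otherwise. The vertices and the short edges form connected *clusters* of diameter at most $\Lambda$. For each pair of distinct clusters joined by a long edge, keep one such edge, and discard all other long edges. The clusters and the kept edges form the graph $H_k$.

Divide each kept edge $e$ into two arms and a central *neck* of length $2\rho$, with midpoint $o_e$. Replace all arms and short edges by necklaces. The *territory* of a cluster consists of the necklaces of its short edges and arms, together with its half-necks. Half-necks count as edges with $b=1$ and $j=0$.

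The rest of the network is at distance at least $\rho$ from $o_e$. Moreover, points of different territories at distance less than $\kappa\rho$ lie on the two halves of one neck. This follows from (6.1), because a path in $\mathcal W$ between different territories passes through the midpoint of a long edge.

Assign to each point of $\mathcal X$ a nearest vertex of $\Gamma$. For a network edge $f$, sample $f$ at unit spacing, including its ends, and join the assigned vertices by geodesics of $\Gamma$. The resulting path $\hat f$ is the *shadow* of $f$. It has at most $C(1+|f|)$ steps and stays within distance $C$ of $f$.

Identify each cluster with the vertex of $\Gamma$ assigned to one of its vertices. This is its hub. For $\Lambda\ge L$, the required properties of $H_k$ follow from Lemma 2, with constants depending only on $C_1$ and the doubling constant. So $L$ can be fixed in advance.

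Let $\mathcal N$ be the set of vertices on shadows, and let $D(x)=d_\Gamma(x,\mathcal N)$. For each $x\in\Gamma$ choose a $d_\Gamma$-nearest vertex of $\mathcal N$ and a territory on whose shadow it lies. Let $\pi x\in H_k$ be the hub of that territory. Then $\pi u=u$ for $u\in H_k$, and $d(x,\pi x)\le C\Lambda$.

The separation of territories has the following consequence. If $\pi x\ne\pi y$ and $D(x)+d(x,y)\le c\rho$, then $e=\{\pi x,\pi y\}$ is an edge of $H_k$ and

$$d(x,o_e)\le C(1+D(x)+d(x,y)).\tag{6.3}$$

The constants here depend only on $G$.

6.3. *The walk.* We shall choose constants in the order $A,a,t,\eta,\Theta,\delta,\Lambda$. The constants $\eta$ and $\delta$ are small, and the others are large.

A *design* on $H_k$ consists of a symmetric function $g_k>0$ and an antisymmetric divergence-free function $J_k$ on its edges, such that

$$|J_k|\le\eta g_k,\qquad g_k(e)\le\exp(L+2A)\,g_k(e')\quad\text{for adjacent edges }e,e'.\tag{6.4}$$

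Put $m_k(u)=\sum_vg_k(u,v)$.

Given a design on $H_k$, and parameters $\xi_e\in[1,\Theta]$ and $\xi_u\in[0,\Theta]$ attached to its edges and vertices, we define a design on $\Gamma=H_{k-1}$. Let $\theta_e=\xi_eg_k(e)$. For an edge $f$ in the territory of $u$, let $w_f=\Lambda^{\beta/2}m_k(u)b(f)$. Counting the vertices of shadows with multiplicity, set

$$W_0(x)=\sum_fw_f\sum_{z\in\hat f}e^{-d(x,z)}+\sum_{u\in H_k}\xi_u\Lambda^\beta m_k(u)e^{-d(x,u)},$$

$$W(x)=\min\Big(W_0(x),\ \inf_e\theta_e\exp\big((d(x,o_e)-t)_+\big)\Big),$$

$$g_{k-1}(x,y)=\sqrt{W(x)W(y)}\;e^{-A(D(x)+D(y))}.$$

The flow $J_{k-1}$ is the sum of two parts.

- Along the shadow of each lane $f$, send the amount $\eta w_f/4$ in the direction of $j$.
- For each edge $e=uv$ of $H_k$, send $J_k(u,v)$ along a fixed simple path from $u$ to $v$. This path uses only the shadows of the neck of $e$ and of the necklaces of the two territories.

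This flow is divergence-free. Since $\log W$ is $1$-Lipschitz, the second inequality of (6.4) holds. We check the first one for large $\Lambda$.

Within distance $\rho/2$ of $o_e$, only the path belonging to $e$ carries flow, and $W\ge g_k(e)$. Elsewhere on $\mathcal N$ we have $W=W_0$. There the lane flows contribute at most $\eta g_{k-1}/2$. The other flows contribute $O(\eta m_k(\pi x))$, whereas

$$W_0(x)\ge c\Lambda^{(\beta-1)/2}m_k(\pi x),\qquad x\in\mathcal N.$$

So (6.4) holds at level $k-1$.

The map $\pi$ is constant on the shadow of each necklace, and takes only the values $u,v$ on the path belonging to $uv$. Hence, for finitely supported antisymmetric $\psi$ on $H_k\times H_k$,

$$\sum_{x,y}J_{k-1}(x,y)\psi(\pi x,\pi y)=\sum_{u,v}J_k(u,v)\psi(u,v).\tag{6.5}$$

Fix a top level $n$, put $g_n=1$ and $J_n=0$, and choose parameters at the levels $1,\dots,n$. This determines designs at all levels $k\le n$. Define

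$$M(x)=2m_0(x),\qquad P(x,x)=\tfrac12,\qquad P(x,y)=\frac{g_0(x,y)+J_0(x,y)}{M(x)}\quad(y\sim x).$$

The measure $M$ is invariant, and (1.1) holds with $\alpha$ independent of $n$ and of the parameters.

A *$k$-step* from $u\in H_k$ is the path $\omega$ of the walk until it hits $H_k\setminus\{u\}$. Let $\zeta_k$ be its duration, and let $|\omega|$ be its maximal distance from $u$ in the unit $r_k$. It is *irregular* if it ends at a nonneighbor of $u$ in $H_k$, or if $|\omega|>L'$. Here $L'$ is a large constant depending only on $G$.

With $T^+$ denoting return times, put

$$\Phi_k(u,v)=M(u)\,\mathbf P_u[S_{T^+_{H_k}}=v]\quad(v\ne u),\qquad\Phi_k(u,u)=0,\qquad\mu_k(u)=\sum_v\Phi_k(u,v).$$

A $k$-step from $u$ ends at $v$ with probability $\Phi_k(u,v)/\mu_k(u)$. Time reversal gives $\sum_v\Phi_k(v,u)=\mu_k(u)$.

For antisymmetric $\psi$ on $H_k\times H_k$, let

$$\partial\psi(u,v,w)=\psi(u,v)+\psi(v,w)+\psi(w,u),\qquad\|\psi\|_u=\sup_{v,w}e^{-a(d(u,v)+d(u,w))}|\partial\psi(u,v,w)|,$$

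again in the unit $r_k$. Note that $\partial\psi(u,v,w)=0$ unless $u,v,w$ are distinct.

We call level $k$ *good* if

$$\Phi_k(u,v)+\Phi_k(v,u)=2g_k(u,v)\qquad\text{for }u\sim v,\tag{6.6}$$

$$\mu_k(u)\,\mathbf E_u\zeta_k=2m_k(u)r_k^\beta,\tag{6.7}$$

$$\mu_k(u)\,\mathbf E_u[e^{a|\omega|};\ \omega\text{ irregular}]\le\delta m_k(u),\tag{6.8}$$

and, for every finitely supported antisymmetric $\psi$,

$$\Big|\sum_{u,v}(\Phi_k-J_k)(u,v)\psi(u,v)\Big|\le\delta\sum_um_k(u)\|\psi\|_u.\tag{6.9}$$

The last condition says that the net flux differs from $J_k$ only by small local cycles. Level $0$ is good, since $\Phi_0=g_0+J_0$.

LEMMA 4. *The constants can be chosen, independently of $n$, so that the following holds whenever $1\le k\le n$ and level $k-1$ is good.*

(a) *Conditions (6.8) and (6.9) hold at level $k$.*

(b) *The left side of (6.7) is smaller than the right side if $\xi_u=0$, and larger if $\xi_u=\Theta$.*

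(c) *The left side of (6.6) is smaller than the right side if $\xi_{uv}=1$, and larger if $\xi_{uv}=\Theta$.*

6.4. *Deduction of Theorem 4.* For each parameter $\xi_i$, let $F_i(\xi)$ be the right side minus the left side of the corresponding equation (6.6) or (6.7). The functions $F_i$ are continuous in the product topology. Indeed, the series defining the designs converge uniformly in $\xi$, and $T^+_{H_k}$ has uniformly geometric tails by (1.1). Note that the left side of (6.7) equals $M(u)\mathbf E_uT^+_{H_k}$.

Map $\xi_i$ to the point of its interval nearest to $\xi_i+F_i(\xi)$. By the Schauder–Tychonoff theorem this map has a fixed point. There, $F_i>0$ is possible only at the upper end of the interval, and $F_i<0$ only at the lower end. By Lemma 4 and induction, all levels $k\le n$ are good.

In the rest of this subsection constants may depend on $\Lambda$, but not on $k$ or $n$. At a good level, a $k$-step ends at any prescribed neighbor with probability at least $c$; see (6.10) below. Also $\mathbf E_u|\omega|\le C$ and $\mathbf E_u\zeta_k\approx r_k^\beta$.

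From $H_{k-1}$, the expected number of $(k-1)$-steps needed to reach $H_k$ is therefore bounded. Summing over the levels, we find that from any vertex $\mathbf ET_{H_k}\le Cr_k^\beta$, and that the expected maximal displacement before $T_{H_k}$ is at most $Cr_k$. Markov's inequality and a bounded number of prescribed $k$-steps give (2.3).

The same bounds give $\sup_x\mathbf E_xT_{H_k\setminus\{u\}}\le Cr_k^\beta$, and hence $\mathbf E_u\zeta_k^2\le Cr_k^{2\beta}$. By the Paley–Zygmund inequality, $\mathbf P_u[\zeta_k>cr_k^\beta]\ge c$. Together with $\mathbf E_u|\omega|\le C$, this gives (2.2).

Finally let $n\to\infty$ along a subsequence on which the transition probabilities converge. Conditions (1.1), (2.2) and (2.3) concern finite times, so they pass to the limit. □

It remains to prove Lemma 4.

6.5. *Preliminary estimates.* Use the unit $r_{k-1}$, and omit the index $k-1$ from $g,J,m,\mu,\Phi$. Let $Y$ and $Y^*$ be the chains on $\Gamma$ with transition probabilities $\Phi(x,y)/\mu(x)$ and $\Phi(y,x)/\mu(x)$.

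Constants $C,c$ may depend on $G,\beta,A,a$, and $C_t,c_t$ also on $t$. The symbols $o(1)$ and $O(\Lambda^{-\infty})$ refer to $\Lambda\to\infty$ with the other constants fixed, uniformly in $k$, the location and the parameters. We write $\bar m$ for $m_k(u)$, where $u$ is a hub at distance $O(\Lambda)$ from the place considered. These values are comparable.

We take $a$ so large that $e^{-ad/2}$ dominates the growth of $m$ and of the number of vertices in balls. Then (6.6), (6.8), and (6.9) for $\psi$ supported on one edge give

$$\begin{gathered}\Phi(x,y)=g(x,y)+J(x,y)+O(\delta m(x))\qquad(x\sim y),\\ \sum_{y\not\sim x}(\Phi(x,y)+\Phi(y,x))e^{ad(x,y)/2}\le C\delta m(x).\end{gathered}\tag{6.10}$$

For small $\delta$, both chains therefore move to each neighbor with probability at least a constant $c_A$ depending only on $G$ and $A$. Also $\mu(x)\approx m(x)\approx W(x)e^{-2AD(x)}$.

If $D(x)\ge1$, an edge at $x$ that does not decrease $D$ has weight at most $e^{L-A}$ times that of an edge that does. For $A$ large and $\delta$ small, both chains thus satisfy

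$$\mathbf E_xe^{D(Y_1)}\le\tfrac12e^{D(x)},\qquad x\notin\mathcal N.\tag{6.11}$$

Let $U_u=\{x:\pi x=u,\ D(x)\le\lambda\}$. From (6.2),

$$\sum_{\pi x=u}m(x)\le C(\Lambda^{s+\beta/2}+\xi_u\Lambda^\beta)\bar m,\qquad|U_u|\le\rho^C\Lambda^{s+1/2}.\tag{6.12}$$

The vertices with $D(x)>c\lambda$ contribute only $O(\Lambda^{-\infty})\bar m$ to the sum. The same bound holds for the total flux of jumps longer than $c\lambda$ from these fibers of $\pi$.

For the remaining jumps between two fibers, use (6.3) and $m(x)\le C\theta_e\exp(d(x,o_e)-2AD(x))$. If $A$ and $a$ are large, then for $e=uv$ and $j\ge0$,

$$\sum_{\pi x=u,\ \pi y=v,\ d(x,o_e)\ge j}\Phi(x,y)\le C\theta_e\exp(-j)+O(\Lambda^{-\infty})\bar m.\tag{6.13}$$

In particular the flux out of $U_u$, which equals the flux into it, is at most $C\Theta\bar m$.

6.6. *The resistance of a territory.* Let $\mathcal R(z)$ be the expected number of visits of $Y$ to $z$ before hitting $H_k$, starting from $z$, divided by $\mu(z)$. It is the same for $Y^*$. The next lemma is where nonreversibility is used: a lane has small resistance however long it is.

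LEMMA 5. *For $z\in U_u$,*

$$\mathcal R(z)\le\rho^C\Lambda^{s-\beta/2}/\bar m+C_t/m(z).\tag{6.14}$$

PROOF. We may assume $z\ne u$. Let $h(x)$ be the probability that $Y$, started at $x$, hits $z$ before hitting $H_k$ or leaving a large finite set. Let $E=\sum_y\Phi(z,y)(1-h(y))$. This is a capacity in the sense of [9], and it decreases to $1/\mathcal R(z)$ as the set grows. Summation by parts and (6.6) give

$$E=\tfrac12\sum_{x,y}\Phi(x,y)(h(x)-h(y))^2\ge\sum_{\text{edges}}g\,(\nabla h)^2.$$

Along any path, the change of $h$ is at most the square root of its resistance $\sum1/g$ times the square root of its energy.

We claim that there are numbers $E_f$ with $\sum_fE_f\le CE$ such that, for each necklace edge $f$ of the territory, the change of $h$ along $\hat f$ is at most

$$\rho^C\big(\sqrt{E_f/w_f}+E/w_f\big)+O(\Lambda^{-\infty}).\tag{6.15}$$

Take for $E_f$ the sum of $w_f(\nabla h)^2$ over the steps of $\hat f$, plus the energy of the edges of $\Gamma$ lying in $\mathcal L(f)$. The definition of $W_0$ and the disjointness of lenses give $\sum E_f\le CE$. If $|f|\le2\rho$, then (6.15) is immediate.

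Otherwise $f$ is a lane. Let $f^\circ$ be its part at distance at least $\rho$ from its ends, and let $Z=\{x\in\Gamma:d(x,f^\circ)\le\lambda\}$. The $\kappa\rho$-neighborhood of $f^\circ$ lies in $\mathcal L(f)$. Hence $Z$ contains no hub of $H_k$, and within distance $C\lambda$ of $Z$ the only shadow is $\hat f$ and $m\le Cw_f$.

Put $\psi(x,y)=1_Z(y)-1_Z(x)$. Summing the equation for $h$ over $Z$ gives

$$0\le\sum_{x,y}\Phi(x,y)\psi(x,y)h(y)\le E.\tag{6.16}$$

Let $p,q$ be the two points of $f$ at distance $\lambda$ from $f^\circ$. Let $\psi_p,\psi_q$ be the restrictions of $\psi$ to pairs in $B(p,\lambda/2)$ and in $B(q,\lambda/2)$. Since $f$ is geodesic, a pair with $\psi(x,y)\ne0$ and $D(x)+d(x,y)\le c\lambda$ lies within $\lambda/4$ of $p$ or $q$. So replacing $\psi$ by $\psi_p+\psi_q$ changes (6.16) by $O(\Lambda^{-\infty})\bar m$.

For the same reason, $\partial\psi_p$ vanishes on triples of diameter at most $c\lambda$ within $c\lambda$ of $\mathcal N$. Thus (6.9) gives

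$$F:=\sum\Phi\psi_p=\sum J\psi_p+O(\Lambda^{-\infty})\bar m=\pm\eta w_f/2+O(\bar m).$$

Since $w_f\ge c\Lambda^{(\beta-1)/2}\bar m$, we have $|F|\ge\eta w_f/4$. Since $\sum\Phi\psi=0$, we have $\sum\Phi\psi_q=-F+O(\Lambda^{-\infty})\bar m$.

Let $\hat p,\hat q$ be vertices of $\hat f$ nearest to $p,q$. A vertex $y\in B(p,\lambda/2)$ is joined to $\hat p$ by descending $D$ and then following $\hat f$. This path lies in $\mathcal L(f)$ and has resistance at most $C\lambda/m(y)$. Consequently

$$\sum_{x,y}\Phi(x,y)|\psi_p(x,y)|\,|h(y)-h(\hat p)|\le\lambda^C\sqrt{w_fE_f},$$

and likewise at $q$. Inserting this in (6.16) and dividing by $|F|$ bounds $|h(\hat p)-h(\hat q)|$ as in (6.15). The two remaining pieces of $\hat f$ have at most $C\rho$ steps. This proves (6.15). The same proof applies to a subsegment of $f$.

Now join $z$ to $u$. Descend $D$ to the shadow of the territory, follow a half-neck away from its midpoint if necessary, and then follow necklace edges. The weights increase geometrically during the descent. Along the neck they increase geometrically after distance $t$, until they reach order $\Lambda^{\beta/2}\bar m$. These two portions therefore have resistance at most $C_t/m(z)+C\rho\Lambda^{-\beta/2}/\bar m$.

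For the last portion, use (6.15) and the Cauchy–Schwarz inequality. By (6.2), $\Sigma:=\sum_f1/w_f\le C\Lambda^{s-\beta/2}/\bar m$. Altogether

$$1=h(z)-h(u)\le\rho^C\big(\sqrt{E\Sigma}+E\Sigma\big)+\sqrt{E\big(C_t/m(z)+C\rho\Lambda^{-\beta/2}/\bar m\big)}+o(1).$$

This implies (6.14). □

By time reversal, the expected number of visits to $x$ before hitting $H_k$, starting from $z$, is at most $\mu(x)\mathcal R(z)$. Counting the jumps out of $U_u$, we get for both chains and $z\in U_u$

$$\mathbf P_z[\text{leave }U_u\text{ before hitting }u]\le C\Theta\bar m\,\mathcal R(z)\le o(1)+C_t\Theta\bar m/m(z).\tag{6.17}$$

6.7. *The first hub.* Let $h_u(x)$ be the probability that $Y^*$, started at $x$, first meets $H_k$ at $u$. Then $\sum_uh_u=1$.

LEMMA 6. *We have $h_u(x)\le C\exp(-8a\,d(x,u)/\Lambda)$. Moreover $h_u(x)=o(1)$ if $d(x,o_e)\le C\lambda$ and $u$ is not an endpoint of $e$.*

PROOF. By (6.11) and (6.10), with probability $1-o(1)$ the chain reaches $\mathcal N$ while staying within distance $C(D(x)+\lambda)$ of $x$.

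Fix $K$, and call $y\in\mathcal N$ *heavy* if $m(y)\ge Km_k(\pi y)$. For large $\Lambda$, all vertices of $\mathcal N$ are heavy except those within a bounded distance of some $o_e$. The bound depends on $K$ and $t$. By ellipticity and (6.11), the expected number of steps from $\mathcal N$ to a heavy vertex is bounded. So with probability $1-o(1)$ a heavy vertex $y$ is reached within a further distance $\lambda$.

From $y$, by (6.17), the chain hits $\pi y$ before leaving $U_{\pi y}$, except with probability $o(1)+C_t\Theta/K$. Since $K$ is arbitrary, the total probability of failure is $o(1)$. As $\lambda=o(\rho)$, this proves the second assertion.

It also shows that, with probability $1-o(1)$, the hitting time $T$ of $H_k$ precedes the exit time $\tau$ from $B(x,C_2\Lambda)$, for a suitable constant $C_2$. Ellipticity gives $\mathbf E_xT\le c_A^{-C\Lambda}$ with $C$ depending only on $G$. We choose $a$ so that this is at most $e^{a\Lambda/8}$. By (6.10),

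$$\mathbf E_y\big[e^{8a\,d(y,Y_1^*)/\Lambda};\ d(y,Y_1^*)>\Lambda\big]\le Ce^{-a\Lambda/4}.$$

Hence $\mathbf E_x[\exp(8a\,d(x,Y^*_\tau)/\Lambda);\tau\le T]=o(1)$. Iterating with the strong Markov property gives $\mathbf E_x\exp(8a\,d(x,Y_T^*)/\Lambda)\le C$, which proves the first assertion. □

6.8. *Proof of Lemma 4.* A $k$-step from $u$ is a concatenation of $(k-1)$-steps, which we call substeps. By time reversal,

$$\mu_k(u)\,\mathbf E_u[\text{number of substeps from }x]=\mu(x)h_u(x).\tag{6.18}$$

*Proof of* (a). Call a substep $\omega$ from $x$ to $y$ *exceptional for $u$* if $|\omega|>\lambda$, or $D(x)>\lambda$, or the hubs $u,\pi x,\pi y$ are distinct. We claim that

$$\sum_x\mu(x)h_u(x)\,\mathbf E_x\big[e^{2a(d(u,x)+|\omega|)/\Lambda};\ \omega\text{ exceptional for }u\big]=o(1)\,m_k(u).\tag{6.19}$$

Sum over the fibers $\pi^{-1}(v)$. The first bound of Lemma 6 dominates both the exponential weight and the growth of $m_k(v)$. By (6.8) and (6.12), substeps of the first two kinds contribute $O(\Lambda^{-\infty})m_k(u)$.

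Any other exceptional substep starts within $C\lambda$ of some $o_e$ with $u\notin e$, by (6.3). For each $e$, these substeps have total flux $O(\Theta\bar m)$ by (6.13). At their starting points Lemma 6 gives $h_u(x)\le o(1)\exp(-4a\,d(x,u)/\Lambda)$. This proves (6.19).

A $k$-step with no exceptional substep moves only between the fiber of $u$ and the fibers of its neighbors. It is therefore regular, if $L'$ is large. The farthest point of an irregular $k$-step either lies within $L'\Lambda$ of $u$ or lies within $C\Lambda$ of an exceptional substep, because a nonneighboring fiber can be entered only by such a substep. So (6.18) and (6.19) give (6.8) at level $k$.

For (6.9), let $\psi$ be given on $H_k\times H_k$, and put $\tilde\psi(x,y)=\psi(\pi x,\pi y)$. Telescoping $\psi(u,\pi\,\cdot)$ along a $k$-step and using (6.18), we obtain

$$\sum_v\Phi_k(u,v)\psi(u,v)=\sum_{x,y}h_u(x)\Phi(x,y)\big(\psi(u,\pi y)-\psi(u,\pi x)\big).$$

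Since $\sum_uh_u=1$, this and (6.5) give

$$\sum(\Phi_k-J_k)\psi=\sum(\Phi-J)\tilde\psi-\sum_u\sum_{x,y}h_u(x)\Phi(x,y)\,\partial\psi(u,\pi x,\pi y).$$

Only exceptional substeps contribute to the last sum. By (6.19) it is at most $o(1)\sum_um_k(u)\|\psi\|_u$ in absolute value.

To the first sum on the right apply (6.9) at level $k-1$. By (6.3), the hubs $\pi x,\pi y,\pi z$ can be distinct only if $D(x)>\lambda$ or $d(x,y)+d(x,z)>\lambda$, since $x$ cannot be close to two necks. Hence

$$\|\tilde\psi\|_x\le C\|\psi\|_{\pi x}\big(1_{\{D(x)>\lambda\}}+e^{-a\lambda/2}\big).$$

By (6.12), that sum is $O(\Lambda^{-\infty})\sum_um_k(u)\|\psi\|_u$. This proves (a).

*Proof of* (b). By (6.18) and (6.7) at level $k-1$, the left side of (6.7) equals $2r_{k-1}^\beta\sum_xh_u(x)m(x)$. So we must compare $\sum_xh_u(x)m(x)$ with $\Lambda^\beta m_k(u)$.

If $\xi_u=\Theta$, the term $x=u$ alone is at least $c\Theta\Lambda^\beta m_k(u)$. This suffices for large $\Theta$.

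Let $\xi_u=0$. By (6.12), the fiber of $u$ contributes $o(\Lambda^\beta)m_k(u)$. For $v\ne u$, (6.17), (6.14) and (6.12) give

$$\sum_{x\in U_v}h_u(x)m(x)\le C\Theta\Big(\rho^C\Lambda^{s-\beta/2}\sum_{x\in U_v}m(x)+C_t\,m_k(v)|U_v|\Big)=o(\Lambda^\beta)\,m_k(v).$$

Here we used $s<\beta/2$ and $\beta>1$. The rest of the fiber of $v$ contributes $O(\Lambda^{-\infty})m_k(v)$. The decay in Lemma 6 allows us to sum over $v$, and the total is $o(\Lambda^\beta)m_k(u)$.

*Proof of* (c). Let $e=uv$ and $\theta=\theta_e$.

Suppose first that $\xi_e=1$. Let $B$ and $B'$ be the sets of vertices of $\Gamma$ within $t/2$ and $t$ of $o_e$. Let $h$ be the probability that $Y$ hits $B$ before leaving $B'$, and put

$$E=\sum_{x\in B}\sum_y\Phi(x,y)(1-h(y)).$$

A $k$-step from $u$ to $v$ either has an exceptional substep or jumps from the fiber of $u$ to that of $v$. The $k$-steps that visit $B$ contribute at most $E$ to $\Phi_k(u,v)$, as one sees by considering the last visit to $B$. By (6.13) and (6.19),

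$$\Phi_k(u,v)\le E+C\theta\exp(-t/2)+o(1)\bar m.$$

Let $\varphi(x)=\min(1,(2-2d(x,o_e)/t)_+)$. Then

$$E=\sum_{x,y}\Phi(x,y)(h(x)-h(y))\varphi(x),\qquad E\ge\sum_{\text{edges}}g(\nabla h)^2.$$

The sum of $m$ over $B'$ and its neighbors is at most $Ct\theta$, and $|\nabla\varphi|\le C/t$. By (6.10), replacing $\Phi$ by $g+J$ in the formula for $E$ costs at most $C\delta t\theta$. The part involving $g$ is at most $\sqrt{CE\theta/t}$. Since $J$ is divergence-free, the part involving $J$ equals

$$\sum_{x,y}J(x,y)h(y)(\varphi(y)-\varphi(x)),$$

which is at most $C\eta\theta$. Thus $E\le C\theta(1/t+\eta+\delta t)$.

Choose $t$ large, then $\eta$ and $\delta$ small, and finally $\Lambda$ large. We obtain $\Phi_k(u,v)<\theta=g_k(e)$, and likewise for $\Phi_k(v,u)$.

Suppose now that $\xi_e=\Theta$. Let $y$ be the vertex of $\Gamma$ assigned to $o_e$. Decomposing at the first visit to $y$ and using (6.18), we get

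$$\Phi_k(u,v)\ge\frac{h_u(y)}{\mathcal R(y)}\,\mathbf P_y[Y\text{ first meets }H_k\text{ at }v].$$

By (6.14), $1/\mathcal R(y)\ge c_t\Theta g_k(e)$. On either side of the neck, a vertex $y'$ of its shadow at distance about $t+j$ from $o_e$ has $m(y')\ge c\,\Theta\bar m\exp(j)$. Choose $j$, depending on $t$ but not on $\Theta$, so that the right side of (6.17) at $y'$ is at most $1/2$.

Both chains go from $y$ to $y'$ along the shadow with probability at least $c_t$. Hence both probabilities in the last display are at least $c_t$, and $\Phi_k(u,v)\ge c_t\Theta g_k(e)$. This exceeds $2g_k(e)$ for large $\Theta$.

All requirements are compatible with the order of constants in Section 6.3. This completes the proof of Lemma 4, and with it the proofs of Theorems 4 and 1. □
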